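\documentclass[12pt,a4paper]{amsart}
\usepackage[left=2.2cm,right=2.2cm,top=3cm,bottom=3.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\IBr}{IBr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\newcommand{\cF}{\mathcal F}
\newcommand{\kk}{\Bbbk}
\newcommand{\FF}{\mathbb F}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fA}{\mathfrak A}
\newcommand{\bG}{\mathbf G}
\newcommand{\bM}{\mathbf M}
\newcommand{\bH}{\mathbf H}
\newcommand{\bT}{\mathbf T}
\newcommand{\heading}[1]{\medskip\begin{center}\textsc{#1}\end{center}}

\begin{document}

\title{Brauer's $k(B)$-conjecture for the prime $5$}
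\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B$ be a $5$-block of a finite group with defect group $D$. We show that $B$ contains at most $|D|$ ordinary irreducible characters, and at most $\frac23|D|$ when $D$ is non-abelian. The proof uses the classification of the finite simple groups and the recent proof of Alperin's weight conjecture.
\end{abstract}

\maketitle

\section{Introduction}
\noindent
Let $G$ be a finite group, let $\ell$ be a prime and let $B$ be an $\ell$-block of $G$ with defect group $D$. Brauer's $k(B)$-conjecture \cite[Problem 20]{Br} predicts that the number $k(B)$ of ordinary irreducible characters in $B$ is at most $|D|$. It was the model for the Malle--Robinson conjecture on simple modules, which Hollenbach \cite{Ho} studied for the exceptional groups of Lie type at bad primes.

When $G$ is $\ell$-solvable, Brauer's conjecture follows from the solution of the $k(GV)$-problem \cite{GMRS}, and Robinson \cite{Ro04} showed that the inequality is then strict for non-abelian $D$.

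When $G$ is arbitrary, one has the quadratic bound of Brauer and Feit \cite{BF} and results for particular defect groups \cite{Sa}. Malle \cite{Ma} proved that no block of a quasi-simple group is a minimal counterexample if $\ell\ge5$. To pass from such a result to all finite groups one needs a reduction theorem. The difficulty is already present for groups with a self-centralising normal $\ell$-subgroup, where it is a form of the non-coprime $k(GV)$-problem \cite{KR,GT,GMar}. We first settle this case for $\ell=5$.

\begin{thm}\label{A}
Let $G$ be a finite group with $C_G(O_5(G))\le O_5(G)$. Then $k(G)\le|G|_5$. If the Sylow $5$-subgroups of $G$ are non-abelian, then $k(G)\le\frac35|G|_5$.
\end{thm}

\noindent
Combining Theorem \ref{A} with a count of the characters in blocks of quasi-simple groups and their extensions, we obtain Brauer's conjecture for the prime $5$ in a sharpened form.

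\begin{thm}\label{B}
Let $B$ be a $5$-block of a finite group with defect group $D$. Then $k(B)\le|D|$. If $D$ is non-abelian, then $k(B)\le\frac23|D|$.
\end{thm}

\begin{cor}\label{C}
Let $B$ be a $5$-block of $G$ with defect group $D$, let $Z$ be a central $5$-subgroup of $G$ and let $\lambda\in\Irr(Z)$. Then at most $|D:Z|$ characters of $B$ lie over $\lambda$, and equality forces $D/Z$ to be abelian.
\end{cor}

Both theorems depend on the classification of the finite simple groups. Theorem \ref{B} also uses the blockwise form of Alperin's weight conjecture, proved in the preprint \cite{OAI}. Without that preprint, it says that Alperin's conjecture for the prime $5$ implies Brauer's. Theorem \ref{A} is independent of \cite{OAI}.

The coprime $k(GV)$-theorem enters only through its statement. We remove the non-abelian composition factors of order divisible by $5$ one at a time. For some of them we cover the conjugacy classes by cosets of $5'$-subgroups (Section \ref{small}). For the others we show that their elements fix few characters (Section \ref{large}). Each factor leaves enough room to pay for the permutations of its conjugates, and Sections \ref{maxab} and \ref{qs} provide the same room for blocks.

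\section{Main tools}
\noindent
All groups are finite unless they are algebraic groups or groups of units. If $G$ acts on $V$, we write $VG$ for the semidirect product. If $y$ normalises $H$, then $k_y(H)$ denotes the number of $H$-classes in the coset $Hy$. It equals the number of $y$-invariant irreducible characters of $H$. The following facts are standard (see \cite{Ga} for the first two).

\begin{lem}\label{basic}
Let $K\le H$ and $N\unlhd H$, and let $y$ normalise $H$ and $N$.
\begin{enumerate}[label=(\alph*)]
\item $k(H)\le|H:K|\,k(K)$ and $k(K)\le|H:K|\,k(H)$.
\item At most $k(H_\theta/N)$ irreducible characters of $H$ lie over $\theta\in\Irr(N)$, with equality if $\theta$ extends to $H_\theta$. At most $|\Omega|\,k(H/N)$ lie over an $H$-stable set $\Omega\subseteq\Irr(N)$.
\item $k_y(H)\le k_{y^j}(H)$ for all $j$, and $|H\langle y\rangle:H|\,k_y(H)\le k(H\langle y\rangle)$.
\item $k_y(H)\le k(H/N)\max_{h\in H}k_{hy}(N)$.
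\end{enumerate}
\end{lem}

\begin{thm}[{\cite{GMRS}}]\label{kGV}
If a $5'$-group $G$ acts faithfully on a $5$-group $V$, then $k(VG)\le|V|$.
\end{thm}

\begin{lem}\label{solv}
If a $5$-solvable group $G$ acts faithfully on an abelian $5$-group $V$, then $k(VG)\le|V|(|G|_5+4)/5$.
\end{lem}
\begin{proof}
Let $u$ run over the classes of $5$-elements of $G$ and let $K_u$ be a Hall $5'$-subgroup of $C_G(u)$. Every class of $VG$ meets a coset $VK_uu$. A $u$-invariant character of $VK_u$ lies over a $u$-invariant character of $V$, so it is trivial on $[V,u]$. By Thompson's $A\times B$-lemma, $K_u$ is faithful on $V/[V,u]$. Hence $k_u(VK_u)\le|V:[V,u]|$, and this is at most $|V|/5$ for $u\ne1$.
\end{proof}

Throughout we put $\sigma:=15/8$. By \cite{Mar05}, a subgroup $\Pi\le\fS_n$ has $k(\Pi)\le3^{(n-1)/2}$ if $n\ne2$. Therefore, for all $n\ge1$,
\begin{equation}\label{perm}
k(\Pi)\le2^{n-1},\qquad k(\Pi)\le\tfrac23\,3^{n/2},\qquad k(\Pi)\le0.57\,\sigma^n .
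\end{equation}

Now we turn to blocks, which are always $5$-blocks over $\kk=\overline{\FF}_5$. We fix a maximal Brauer pair $(D,B_D)$ of $B$, with subpairs $(Q,B_Q)$ and fusion system $\cF=\cF_B$. For centric $Q$, let $\alpha_Q\in H^2(\Out_\cF(Q),\kk^\times)$ be the K\"ulshammer--Puig class (see \cite[\S8.14]{Li}).

\begin{thm}[{\cite{OAI}}]\label{AWC}
The number of irreducible Brauer characters of a block equals the number of conjugacy classes of its weights.
\end{thm}

\noindent
As observed in \cite{KLLS}, applying this to all subsections of $B$ gives
\begin{equation}\label{local}
k(B)=\sum_{(Q,x)}z\big(\kk_{\alpha_Q}C_{\Out_\cF(Q)}(x)\big).
\end{equation}
Here $(Q,x)$ runs over the $\cF$-classes of pairs with $Q$ centric and $x\in Z(Q)$, and $z$ counts the projective simple modules.

\begin{lem}\label{normaliser}
Let $R\unlhd D$ and let $B'$ be the block $B_R$ of $N_G(R,B_R)$. If $Q$ is $\cF$-centric and all $\cF$-isomorphisms between conjugates of $Q$ lie in $N_\cF(R)$, then $Q$ contributes the same amount to \eqref{local} for $B$ and for $B'$. In particular, $k(B)=k(B')$ if $R\unlhd\cF$.
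\end{lem}
\begin{proof}
The block $B'$ has fusion system $N_\cF(R)$, and its class at $QR$ is the restriction of $\alpha_{QR}$. The stabiliser of $Q$ in $\Aut_{N_\cF(R)}(QR)$ maps onto $\Aut_\cF(Q)$ with a $5$-group as kernel. The classes $\alpha_Q$ and $\alpha_{QR}$ have the same pull-back to this stabiliser \cite[\S8.14]{Li}. So the two blocks have the same class at $Q$.
\end{proof}

Let $b$ be a $G$-stable block of $N\unlhd G$, and let $G[b]$ be the group of elements of $G$ acting on $\kk Nb$ as inner automorphisms. The idempotents of the blocks covering $b$ lie in the group algebra of $G[b]$ \cite{Da}. If $G=G[b]$ and $G/N$ is a $5'$-group, then every block covering $b$ is Morita equivalent to $b$ \cite{Ku}.

\begin{lem}\label{transfer}
Let $B$ cover the $G$-stable block $b$ of $N\unlhd G$. For suitable maximal Brauer pairs, $Z(O_5(\cF_b))\le O_5(\cF_B)$. If $G/N$ is a $5'$-group, then $O_5(\cF_b)=O_5(\cF_B)$.
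\end{lem}
\begin{proof}
Put $D_0=D\cap N$ and choose $b_{D_0}$ covered by $B_{D_0}$. Applying Brauer homomorphisms, we see that $B_Q$ covers $b_Q$ for all $Q\le D_0$. Let $R=Z(O_5(\cF_b))$, and let $g$ conjugate $(Q,B_Q)$ to $(Q',B_{Q'})$, where $Q\le R$. After changing $g$ by an element of $C_G(Q')$, it conjugates $b_Q$ to $b_{Q'}$. By the Frattini argument $g=hn$ with $h\in N_G(D_0,b_{D_0})$ and $n\in N$. As $h$ normalises $R$, we get $Q'\le R$. So $R$ is abelian and strongly closed, hence normal in $\cF_B$ \cite[\S I.4]{AKO}.

Let $G/N$ be a $5'$-group. The group $N_G(Q,B_Q,b_Q)$ induces $\Aut_{\cF_B}(Q)$, and its $5$-elements lie in $N$. Conversely, $N_N(Q,b_Q)$ centralises $C_G(Q)/C_N(Q)$. So it acts through linear characters on Dade's twisted group algebra, whose idempotents determine the blocks of $C_G(Q)$ covering $b_Q$ \cite{Da}. Hence its $5$-elements fix $B_Q$. Thus the groups $O^{5'}(\Aut(Q))$ are the same in both fusion systems. Let $\cF_*$ be the subsystem they generate. Each of the two systems is generated by $\cF_*$ and by automorphisms of $D$ normalising $\cF_*$. So both have $O_5(\cF_*)$ as their largest normal subgroup.
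\end{proof}

The proof of the next lemma uses a pairing that goes back to \cite{Da}.

\begin{lem}\label{gamma}
Let $N\unlhd X$ have index prime to $5$, and let $B$ cover the block $c$ of $N$ with defect group $D$. Let $A=C_D(A)$ be characteristic in $D$ and put $W=\Aut_{\cF_c}(A)$. Then
\[k(B)\le k(c)\,|W:W'|\,k(\Gamma)\]
for some $5'$-subgroup $\Gamma$ of $N_{\Aut(A)}(W)/W$.
\end{lem}
\begin{proof}
We may assume that $c$ is stable. Let $C$ be the stabiliser of $c_A$ in $C_X(A)$. By the Frattini argument, $X/NC$ embeds in $N_{\Aut(A)}(W)/W$. For $g\in C$, the canonical character of $c_A$ has $m=|N\langle g\rangle:N|$ extensions to $C_N(A)\langle g\rangle$, lying in $m$ different blocks. The group $W$ multiplies them by linear characters. This defines a bilinear pairing of $W$ with $NC/N$. Its kernel $X_0/N$ has index at most $|W:W'|$ in $NC/N$.

If $g\in X_0$, then these $m$ blocks are pairwise non-conjugate. Since $A$ is characteristic in $D$, they induce $m$ different blocks of $N\langle g\rangle$ covering $c$. Hence $X_0\le X[c]$, and the blocks of $X_0$ covering $c$ have $k(c)$ characters. Now apply Lemma \ref{basic}(b) in the stabiliser of one of them.
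\end{proof}

\begin{lem}[{cf.\ \cite{Ro92}}]\label{central}
Let $Z$ be a central $5$-subgroup of $G$, let $\lambda\in\Irr(Z)$ and let $\bar B$ be the block of $\bar G=G/Z$ dominated by $B$. Then at most $k(\bar B)$ characters of $B$ lie over $\lambda$.
\end{lem}
\begin{proof}
By Brauer's second main theorem, the span of these characters is a direct sum indexed by the classes of subsections $(\bar x,\bar B_{\bar x})$. The summand consists of the elements of $\mathbb C\IBr(B_x)$ that transform by a certain linear character under the stabiliser of $B_x$ in the preimage of $C_{\bar G}(\bar x)$. Its dimension is at most the number of orbits of this stabiliser on $\IBr(B_x)$. That number is $|\IBr(\bar B_{\bar x})|$, because $C_G(x)$ is normal of $5$-power index in the preimage.
\end{proof}

\section{The small simple groups}\label{small}
\noindent
We use the notation and the class lists of \cite{Atlas}. For a simple group $S$, let $o(S)$ be the largest class number of a subgroup of $\Out(S)$.

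\begin{definition}
A non-abelian simple group $S$ of order divisible by $5$ is \textbf{small} if it is alternating, of Lie type in characteristic $5$, or one of
\[L_2(11),\ L_2(16),\ L_5(2),\ U_4(2),\ S_6(2),\ O_8^+(2),\ M_{11},\ M_{12}.\]
Otherwise it is \textbf{large}. We put $\mu(S)=|S|_5/\sigma$ if $S$ is small, $\mu(S)=|S|_5/(\sigma\,o(S))$ if $S$ is large, and $\mu(S)=|S|_5$ for all other simple groups. For any group $G$, let $\mu(G)$ be the product of the values of $\mu$ on the composition factors of $G$.
\end{definition}

\begin{prop}\label{cover}
Let $X=H/N$ be almost simple with small socle $S$, and let $X/S$ be a $5'$-group. Suppose that the preimage of every $5'$-subgroup of $X$ has at most $\beta$ classes. Then $k(H)\le\mu(S)\beta$.
\end{prop}
\begin{proof}
For $K\le X$ with preimage $\tilde K$ and $y\in N_X(K)$, call $k_y(\tilde K)/\beta$ the \emph{cost} of the coset $Ky$. If a family of cosets meets every class of $X$, then $k(H)/\beta$ is at most their total cost. If $K$ is a $5'$-group, then $Ky$ costs at most $1/|K\langle y\rangle:K|_{5'}$ by Lemma \ref{basic}(c). We use two kinds of cosets.

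(1) Let $s$ have odd order and let $K$ be a Sylow $2$-subgroup of $C_X(s)$. Then $Ks$ meets every class whose odd part is conjugate to $s$, and it costs at most $1/|\langle s\rangle|_{5'}$.

(2) Let $K$ be a $5'$-group centralised by a subgroup $J\cong\fA_5$, and let $u\in J$ have order $5$. We claim that $Ku$ costs at most $3/8$. Let $C\le J$ have order $3$. The $J$-orbits on $\Irr(\tilde K)$ containing a fixed point of $u$ have length $1$, $6$ or $12$. They contain $1$, $1$, $2$ fixed points, and they lie under $3$, $2$, $4$ characters of the preimage of $KC$. Hence
\[k_u(\tilde K)\le\tfrac1{16}k(\tilde K)+\tfrac5{16}k(\widetilde{KC})\le\tfrac38\beta .\]

Suppose first that $|S|_5=5$, so that $\mu(S)=8/3$. The following table lists the orders of the non-trivial classes of odd $5'$-elements. It also gives a number $m$ of cosets as in (2) which together meet all $5$-singular classes. Each entry is the worst case in its row. For the class of order $10$ in $\Aut(\fA_6)$ we use Lemma \ref{basic}(c) to pass to its square.
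\[
\begin{array}{|l|l|c|c|}\hline
X&\text{orders}&m&\text{total cost}<\\ \hline
\fA_5,\ \fS_5,\ \fA_6,\ \fS_6,\ M_{10},\ \Aut(\fA_6)&3,3&2&2.42\\
\fA_7,\ \fS_7,\ \fA_8,\ \fS_8&3,3,7,7&1&2.33\\
\fS_9,\ S_6(2),\ U_4(2).2&3,3,3,7,9&1&2.63\\
L_5(2),\ L_5(2).2&3,3,7,7,21,21,\text{ six times }31&1&2.62\\
M_{11},\ M_{12},\ M_{12}.2&3,3,11,11&1&2.23\\ \hline
\end{array}
\]
In $\fA_9$, the classes of cycle types $(3^3)$ and $(9)$ have centralisers of odd order, and they all meet one non-trivial coset of the base group of $C_3\wr C_3$. So the total cost is at most $1+\frac33+\frac17+\frac38<\frac83$. In $U_4(2)\cong S_4(3)$ every $5'$-element lies in a conjugate of one of the two maximal parabolic subgroups in characteristic $3$. These are $5'$-groups, so the total cost is at most $2+\frac38$.

The remaining groups with $|S|_5=5$ are $PGL_2(9)$ and those with socle $L_2(11)$ or $L_2(16)$. Let $C\le X$ be cyclic of order $8$, $11$ or $17$ respectively. An orbit $X/Y$ on $\Irr(N)$ lies under at most $k(Y)$ characters of $H$. If $S\not\le Y$, then $k(Y)\le|X:Y|$. By Lemma \ref{basic}(a) it suffices to see this for the maximal such $Y$, and the closest cases are the Borel subgroups, with at most $q$ classes and index $q+1$. If $S\le Y$, then the orbit lies under $n_Y=|X:YC|\,|Y\cap C|$ characters of $\tilde C$, and $k(Y)\le|X:Y|+\frac32n_Y$. Indeed, $k(\fA_6)=7$, and otherwise $k(Y)\le11$, $13$, $17$ respectively. Therefore $k(H)\le k(N)+\frac32k(\tilde C)\le\frac52\beta$.

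Now let $|S|_5\ge25$, so that $\mu(S)>13$. If $S=O_8^+(2)$, or $S=\fA_n$ with $n\le14$, then $X$ has at most $25$ classes of odd order, and at most four of them consist of $5$-elements. By (1) the total cost is at most $11$. For $15\le n\le19$ there are at most $60<\mu(S)$ classes of odd order. For $n\ge20$ their number is at most twice the number of partitions of $n$ into odd parts, which is less than $5^{\lfloor n/5\rfloor}/2$.

If $S=L_2(5^f)$, then every element of $X$ normalises a Sylow $5$-subgroup or a maximal torus of $S$. So three Hall $5'$-subgroups of solvable subgroups meet all $5'$-classes. Two cosets of $5'$-groups meet the other classes, and the total cost is at most $5$. For all other groups in characteristic $5$, the class numbers in \cite{FG,Atlas} give
\begin{equation}\label{defchar}
o(S)k(S)\le|S|_5/\sigma,
\end{equation}
the closest case being $L_3(5)$ with $o(S)k(S)=60$. Here $k(H)\le k(X)\beta$ suffices.
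\end{proof}

\section{The large simple groups}\label{large}
\noindent
Let $S$ be large. Let $P(S)$ be the least index of a proper subgroup of $S$, put $\pi(S)=P(S)\log_2P(S)$, and define $\Lambda(S)$ by
\begin{equation}\label{Lambda}
\frac{k(S)}{\Lambda(S)}+\frac{|S|_5}{P(S)}=\mu(S).
\end{equation}

\begin{lem}\label{data}
Let $S$ be large.
\begin{enumerate}[label=(\alph*)]
\item $P(S)\ge\max\{20,3o(S)\}$ and $\Lambda(S)\le o(S)k(S)\le\pi(S)\le|S|$.
\item $S$ has a Sylow subgroup of order prime to $5$ and at least $2o(S)$.
\item Let a quasi-simple cover of $S$ act non-trivially and absolutely irreducibly in dimension $d$ over a finite field $K$ of characteristic $5$. For non-central $x$, let $\nu(x)$ be the minimum of $\lceil d/2\rceil-1$ and the codimension of a largest eigenspace of $x$. Then $|K|^{\nu(x)}\ge\Lambda(S)$, unless $S=U_5(2)$ and $d=10$. In that case $\nu(x)\ge2$, and $\nu(x)\ge4$ for $x$ of order $3$ or $11$.
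\end{enumerate}
\end{lem}
\begin{proof}
The inequality $\Lambda(S)\le o(S)k(S)$ follows from $P(S)\ge3o(S)$. The rest of (a) is read off from the minimal degrees and class numbers in \cite{KL,FG,Atlas}. For (b), take the defining prime, or the prime $2$ if $S$ is sporadic.

If $S$ is generated by $\alpha$ conjugates of the image of $x$, then every eigenspace has codimension at least $d/\alpha$. By \cite{GS} we may take $\alpha=3$ for $L_2(q)$, $L_3(q)$ and $U_3(q)$. For the other classical groups we may take the dimension $n$ of the natural module, or $n+1$ for $S_4(q)$ and $S_n(2^f)$. For exceptional groups we may take the untwisted rank plus $3$, or $8$ in type $F_4$. For sporadic groups $\alpha=6$ will do \cite{DPZ}. Thus $\nu(x)\ge\nu_0:=\min\{\lceil d/\alpha\rceil,\lceil d/2\rceil-1\}$. The lower bounds for $d$ in \cite[Table 5.3.A]{KL} and \cite{HM} give $o(S)k(S)\le5^{\nu_0}$, except for the following groups.
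\[
\begin{array}{|l|ccccccc|}\hline
S&L_3(4)&U_4(3)&U_5(2)&S_6(3)&Sz(8)&J_2&Suz\\ \hline
\Lambda(S)<&49&41&37&57&14&4&7\\
d\ge&6&6&10&13&8&6&12\\
\nu_0\ge&2&2&2&3&2&1&2\\ \hline
\end{array}
\]
In the last four cases $\Lambda(S)\le5^{\nu_0}$. In the first three, $\nu_0\ge3$ unless $d$ is minimal. The two modules of dimension $6$ belong to covers with centre of order $6$, so $|K|\ge25$. On the module of dimension $10$ for $U_5(2)$, the elements of order $3$ have traces $-5$, $-2$, $1$ or $4$. So their eigenspaces have dimension at most $6$, and the same holds for elements of order $11$.
\end{proof}

\noindent
Part (a) shows that $k(J)\le|J|\,\mu(J)$ for every group $J$.

\begin{definition}
A group $G$ is \textbf{tame} if every non-abelian chief factor of order divisible by $5$ is simple, and $G$ induces only inner automorphisms on those which are large.
\end{definition}

\begin{thm}\label{tame}
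Let $G$ be tame and let $V$ be a finite $\FF_5G$-module whose kernel is a $5$-group. Then $k(VG)\le\mu(G)|V|$.
\end{thm}

\begin{cor}\label{linear}
Let $V$ be a finite faithful $\FF_5G$-module. Then $k(VG)\le|G|_5|V|$. If $G$ is not $5$-solvable, then $k(VG)\le0.57\,|G|_5|V|$, and if moreover $|G|_5=5$, then $k(VG)\le\frac83|V|$.
\end{cor}
\begin{proof}
Let $R$ be the largest normal $5$-solvable subgroup of $G$. If $R\ne G$, let $M/R\cong S^n$ be a chief factor. Let $G_1$ consist of the elements which normalise each of its simple factors and, if $S$ is large, induce inner automorphisms on them. Then $k(G/G_1)\,\mu(S)^n\le0.57\,|S|_5^n$ by \eqref{perm}, and for $n=1$ the constant is $1/\sigma$. Repeat this in $G_1/M$, and so on. We reach a tame subnormal subgroup, to which we apply Theorem \ref{tame}. Lemma \ref{basic}(b) gives the result.
\end{proof}

We prepare the proof of Theorem \ref{tame} with three lemmas.

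\begin{lem}\label{frattini}
A tame group $H$ has a solvable $5'$-subgroup of order at least $|H|_5/\mu(H)$. Hence $|H|_5/\mu(H)$ is at most $3^{m-1}$ if $H\le\fS_m$, and at most $|U|^2$ if $H$ has a faithful $\FF_5$-module $U$.
\end{lem}
\begin{proof}
Let $M$ be a minimal normal subgroup and let $\bar J\le H/M$ be given by induction. If $M$ is small or large, choose a Sylow subgroup $R$ of $M$ of order prime to $5$ and at least $|M|_5/\mu(M)$. Otherwise put $R=1$. Let $J\le N_H(R)$ be minimal with image $\bar J$. Then $J\cap M\le\Phi(J)$, and $JR$ is as required. The two bounds are those of Dixon \cite{Di} for solvable permutation groups and of P\'alfy and Wolf for coprime solvable linear groups (see \cite{MW}).
\end{proof}

Call a group \textbf{$S$-headed} if it has a unique maximal normal subgroup, with non-abelian simple quotient $S$. Its non-trivial quotients are again $S$-headed. The next lemma is a version of an argument of Feit and Tits \cite{FT}.

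\begin{lem}\label{structure}
Let $G\le GL(V)$ be irreducible over a prime field, and let $L\unlhd G$ be $S$-headed but not quasi-simple. Let $V=V_1\oplus\dots\oplus V_m$ be a $G$-invariant decomposition into $L$-submodules with $m$ maximal. Let $G_1$ and $L_1$ be the groups induced on $V_1$ by its stabiliser and by $L$. Then one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item $G_1$ permutes primitively the summands of a decomposition of $V_1$, and $L_1$ permutes them non-trivially.
\item $G_1$ is primitive and has a normal subgroup $E$ which is a central product of $t$ conjugate quasi-simple groups, permuted non-trivially by $L_1$.
\item $G_1$ is primitive and has a normal $p$-subgroup $E$ which is extraspecial, or the central product of an extraspecial group with $C_4$. The group $G_1$ is irreducible on $E/Z(E)$, and $L_1$ acts non-trivially on it.
\end{enumerate}
\end{lem}
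\begin{proof}
If $G_1$ is imprimitive, then (i) holds by the maximality of $m$. Otherwise its abelian normal subgroups are cyclic, hence centralised by the perfect group $L_1$. So $F^*(L_1)$ is non-abelian. Let $E$ be a minimal non-abelian normal subgroup of $G_1$ inside the layer of $L_1$ or inside some $O_p(L_1)$. The group $L_1$ is not quasi-simple, since otherwise the maximal normal subgroup of $L$ would be central. So $L_1$ has no normal component, by Schreier's conjecture, and (ii) holds in the first case. In the second case every proper $G_1$-invariant subgroup of $E$ is cyclic and central in $L_1$. This gives the structure in (iii). Finally, $L_1$ does not centralise $E$, so it acts non-trivially on $E/Z(E)$ by the three subgroups lemma.
\end{proof}

\begin{lem}\label{primitive}
Let $S$ be large, let $L\unlhd G$ be $S$-headed and let $C$ be the centraliser in $G$ of the quotient $S$ of $L$.
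\begin{enumerate}[label=(\alph*)]
\item If $G\le GL_n(2)$ is irreducible and $n\le14$, then $L$ is quasi-simple and $|C|\le2^n$. If $n\le11$, then $L$ is irreducible and $|C|\le3$.
\item If $G$ is a primitive permutation group in which every non-trivial element moves at least $\omega$ points, then $|C|\,\pi(S)\le2^{\omega/2}$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) No large group is a section of $\fS_{14}$, of $Sp_4(3)$, of $SL_2(p)$ with $p\le13$, or of $GL_5(2)$. So $L$ is quasi-simple by Lemma \ref{structure}, it is centralised by $C$, and it has at most two irreducible summands. Their endomorphism fields have order at most the square root of the order of a summand. This gives $|C|\le2^n$. For $n\le11$ there is one summand. Its endomorphism field has order at most $4$, because $GL_2(16)$, $GL_2(32)$ and $GL_3(8)$ have no large sections.

(b) Let $n$ be the degree. If $G$ is almost simple, then $C=1$. By \cite{GMag}, either $\omega\ge n/2$, or $S$ is symplectic or orthogonal over $\FF_2$ with $n\ge119$ and $\omega\ge n/3$. This settles $n\ge29$. Otherwise $S$ is $L_2(19)$, $L_3(4)$, $M_{22}$, $M_{23}$ or $M_{24}$, where $n\le24$ and $\omega\ge14$.

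In general $|C|\pi(S)\le|G|$. Suppose that $G$ is neither almost simple nor affine. Then $S$ is a regular normal subgroup or is involved in permuting $t\ge20$ factors of the socle. In particular $n>600$. By \cite{Mar02,LS}, either $|G|\le n^{1+\log_2n}$ and $\omega\ge n/3$, or $G\le\fS_j\wr\fS_t$ and $\omega\ge j^{t-1}$ for some $j\ge5$. In both cases $|G|\le2^{\omega/2}$.

Let $G$ be affine of degree $n=p^e$. Then $\omega\ge n/2$, and $|G|\le n^{e+1}\le2^{n/4}$ unless $n\in\{64,81,128,256\}$. For $n=128$ and $n=256$ we use (a) and $P(S)<n$. In the other two cases, $S$ is $L_6(2)$, $L_3(4)$ or $L_4(3)$, and $|C|$ is at most $64$, $192$ or $162$ respectively. So $|C|\pi(S)<2^{16}$.
\end{proof}

For the rest of this section, $(G,V)$ is a counterexample to Theorem \ref{tame} with $|VG|$ minimal. Thus Corollary \ref{linear} holds for all smaller pairs. By Lemma \ref{basic}(b), $V$ is faithful. It is also irreducible: for a proper submodule $U\ne0$ we could apply the theorem to the normal subgroup $UC_G(V/U)$ and to its quotient. By Lemma \ref{solv}, $G$ has a small or large chief factor $S$. Put
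\[N=C_G(S),\qquad\beta=\mu(N)|V|.\]
If $S$ were small, then passing to a Hall subgroup and using Lemma \ref{basic}(a) would show that $|G/N:S|$ is prime to $5$. Proposition \ref{cover} would then give $k(VG)\le\mu(G)|V|$. So $S$ is large and $G/N=S$.

Let $y$ normalise $H\le GL(V)$ and let $V=U_1\oplus\dots\oplus U_c$, where the $U_j$ are stable under $H\langle y\rangle$. Let $H_j$ be the group induced on $U_j$ by $C_H(U_{j+1}\oplus\dots\oplus U_c)$. Repeating the argument behind Lemma \ref{basic}(d) along the corresponding normal series of $VH$, we find $y_j\in Hy$ with
\begin{equation}\label{chain}
k_y(VH)\le\prod_jk_{y_j}(U_jH_j),\qquad\mu(H)=\prod_j\mu(H_j).
\end{equation}
Below, $H$ will be normal in $G$ and contained in $N$. The groups $H_j\langle y_j\rangle$ are then tame sections of $N\langle y\rangle<G$, so the theorem holds for them.

\begin{lem}\label{cycle}
Let $H\unlhd G$ lie in $N$ and stabilise each summand of a $G$-invariant decomposition of $V$. Let $y\in G$ be an $r$-element, for a prime $r\ne5$, which moves $n$ summands. Then $k_y(VH)\le2^{-n/2}\mu(H)|V|$.
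\end{lem}
\begin{proof}
Apply \eqref{chain} to the cycles of $y$, pass to suitable powers by Lemma \ref{basic}(c), and apply \eqref{chain} again. This reduces us to a tame group $H\langle y\rangle$, faithful on $U=U_1\oplus\dots\oplus U_r$, where $H$ stabilises the $U_i$ and the $r$-element $y$ permutes them cyclically. We must show that $k_y(UH)\le2^{-r/2}\mu(H)|U|$. Lemma \ref{basic}(c) gives the factor $1/r$, which suffices for $r\le3$.

Let $r\ge7$ and let $T$ be a $y$-stable Sylow $r$-subgroup of $H$. For $t\in Ty$, the group $C_H(t)$ is faithful on $U_1$, so $|C_T(t)|\le|U_1|^2$ by \cite{MW}. Hence $UHy$ contains at most $|U_1|^2$ classes of $r$-elements. The classes with $r$-part $t$ number at most $k(C_U(t)C_H(t))$. Since $C_U(t)\cong C_{U_1}(t^r)$ is a direct summand of $U_1$, this is at most $|H|_5|U_1|$ by Corollary \ref{linear}. The kernels of $H$ on the $U_i$ are conjugate and intersect trivially, so they cover no small or large chief factor. Thus $|H|_5\le\mu(H)|U_1|^2$ by Lemma \ref{frattini}. Altogether $k_y(UH)\le\mu(H)|U_1|^5$, and $5^{5-r}\le2^{-r/2}$.
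\end{proof}

\begin{prop}\label{decay}
Let $xN\in S$ have prime order $r\ne5$. Then $k_x(VN)\le\beta/\Lambda(S)$, except possibly when $S=U_5(2)$ and $r=2$. If the exception occurs, then $k_x(VN)\le\beta/25$ for $r=2$ and $k_x(VN)\le\beta/625$ for odd $r$.
\end{prop}
\begin{proof}
Let $L$ be minimal among the normal subgroups of $G$ not contained in $N$. Then $L$ is $S$-headed.

Suppose that $L$ is quasi-simple. It commutes with $N$, and we may take $x$ to be an $r$-element of $L$. Write $V=U\otimes_KV'$, where $U$ is an absolutely irreducible $KL$-module of dimension $d$ and $N$ is faithful on $V'$. By minimality, $k(N)\le k(V'N)\le\mu(N)|V'|$. Let $e$ be the largest dimension of an eigenspace of $x$ on $U$. Then $|C_V(nx)|\le|V'|^e$ for all $n\in N$, so $k_x(VN)\le\mu(N)|V'|^{e+1}$ by Lemma \ref{basic}(d). If $e>d/2$, then the corresponding eigenvalue lies in $K$. Split off one eigenvector, with $x$-stable complement $U_0$. Lemma \ref{basic}(d), applied to the normal subgroup $U_0\otimes V'$, now gives $k_x(VN)\le\mu(N)|V'|^e$. In both cases $k_x(VN)\le\beta|K|^{-\nu(x)}$, and we conclude by Lemma \ref{data}(c).

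Otherwise Lemma \ref{structure} applies. Let $N_0$ be the kernel of $N$ on $\{V_1,\dots,V_m\}$. By \eqref{perm} and Lemma \ref{frattini}, $k(N/N_0)\le6^{m-1}\mu(N/N_0)$. By Lemma \ref{basic}(c),(d) it therefore suffices to find $\delta\le\min\{1/6,1/\Lambda(S)\}$ such that
\begin{equation}\label{goal}
k_y(VN_0)\le\delta^m\mu(N_0)|V|\qquad\text{for all $r$-elements }y\in G\setminus N .
\end{equation}
Note that an element of $G\setminus N$ which stabilises $V_1$ acts non-trivially on the quotient $S$ of $L_1$. So it acts non-trivially on the summands in case (i), and on $E/Z(E)$ in cases (ii) and (iii).

\emph{Case (i).} Let $C$ and $\omega$ be as in Lemma \ref{primitive}(b) for the primitive permutation group. Refine every $V_i$ accordingly, and let $H$ be the kernel of $N_0$ on the new summands. Then $k(N_0/H)\le|C|^m\mu(N_0/H)$. The $r$-part of any element of $N_0y$ moves at least $m\omega$ summands. By Lemma \ref{cycle}, \eqref{goal} holds with $\delta=|C|2^{-\omega/2}\le1/\pi(S)$.

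In the other two cases write $V_1=U\otimes_KV'$, where $U$ is an absolutely irreducible $KE$-module of dimension $d$. Put $v=|V'|$ and $e=|E:Z(E)|$. Let $N_1$ be the image of $N_0$ in $G_1$, and let $\kappa$ be the order of its image in $\Out(E)$. If $H\le N_1$ is tame, then $C_H(E)$ is faithful on $V'$, and so
\begin{equation}\label{kH}
k(C_H(E))\le\mu(C_H(E))\,v,\qquad k(H)\le\mu(H)\,\kappa ev.
\end{equation}
We apply \eqref{chain} to the cycles of $y$ on the $V_i$. On a cycle of length $l\ge2$, each element of the coset has at most $v^d\le v^{dl/2}$ fixed points. So this cycle contributes a factor of at most $(\kappa ev^{1-d/2})^l$ towards \eqref{goal}. In both cases below this is at most $\delta^l$. It remains to treat a summand fixed by $y$, say $V_1$, with its group $H\le N_1$.

\emph{Case (ii).} Here $d=d_1^t$ with $d_1\ge2$ and $t\ge P(S)\ge20$. The eigenspaces on $U$ of a non-central element of $E$ have codimension at least $d/d_1$. Each $g\in Hy$ has such an element as a commutator, so $|C_{V_1}(g)|\le v^{d-d/(2d_1)}$. By \eqref{kH} we may take $\delta=\kappa ev^{1-d/(2d_1)}$. Since $\kappa e\le v^{2td_1^2}\,t!$ and $|S|\le t!$, we get $\delta\le1/|S|$.

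\emph{Case (iii).} Here $d=p^a$ and $e=p^{2a}$. An element inducing a non-trivial inner automorphism on $E$ has at most $v^{d/2}$ fixed points on $V_1$. As in (ii), the elements of $Hy$ then have at most $v^{3d/4}$. Let $H_0\le H$ be the subgroup inducing inner automorphisms. For $y'\in Hy$ we have
\[k_{y'}(V_1H_0)=\frac1{|H_0|}\sum_{g\in H_0y'}\ \sum_{h\in C_{H_0}(g)}\big|V_1:[V_1,g]+[V_1,h]\big|\le k(C_H(E))\,v^{3d/4}+k(H_0)\,v^{d/2},\]
where we separated the terms with $h\in C_H(E)$ from the others. By \eqref{kH} and Lemma \ref{basic}(d) we may take
\[\delta=\kappa\,(v^{1-d/4}+p^{2a}v^{1-d/2}).\]
Now $v$ is a power of $5$ with $v\equiv1\pmod p$, and $\kappa|S|\le|GSp_{2a}(p)|\le p^{2a^2+a+1}$. As $S$ is a large section of $Sp_{2a}(p)$, this gives $\delta\le1/|S|$, unless $p=a=3$, or $p=2$ and $4\le a\le7$. If $p=a=3$, then $S=S_6(3)$, $\kappa\le2$ and $v\ge25$, so $\delta<10^{-7}$. If $p=2$, then $Z(E)$ consists of scalars and Lemma \ref{primitive}(a) bounds $\kappa$. For $a\ge5$ we get $1/\delta\ge2a\,4^a\ge\pi(S)$. For $a=4$, the group $S$ is $S_4(4)$, $O_8^-(2)$ or $S_8(2)$. Then $\kappa\le3$, $1$, $1$ and $\Lambda(S)<9$, $31$, $7$ respectively, while $\delta<\kappa/88$.
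\end{proof}

\begin{proof}[Proof of Theorem \ref{tame}]
Let $c$ be the number of classes of $5$-elements of $S$, including the identity. Assume first that the exception in Proposition \ref{decay} does not occur. By Lemma \ref{basic}(c), at most $\beta/\Lambda(S)$ classes of $VG$ lie over each of the other $k(S)-c$ classes of $S$.

The number of classes of $VG$ over the class of $u\in S$ is at most the number of $C_S(u)$-orbits on the $u$-invariant characters of $VN$. So an $S$-orbit on $\Irr(VN)$ with stabiliser $Y$ accounts for at most as many classes over $5$-elements as $Y$ has classes of $5$-elements. There are at most $\beta/\Lambda(S)$ fixed points, each accounting for at most $c$. There are at most $\beta/P(S)$ other orbits, each accounting for at most $|S|_5$. By \eqref{Lambda},
\[k(VG)\le\beta\Big(\frac{k(S)}{\Lambda(S)}+\frac{|S|_5}{P(S)}\Big)=\mu(G)|V|,\]
a contradiction. In $U_5(2)$, only six of the $47$ classes have even order prime to $3$ and $11$. So in the exceptional case the term $k(S)/\Lambda(S)>1$ may be replaced by $\frac6{25}+\frac{41}{625}$, and we reach the same contradiction.
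\end{proof}

\section{The blocks whose defect groups have an abelian maximal subgroup}\label{maxab}

\begin{prop}\label{indexp}
Let $B$ be a block whose defect group $D$ has an abelian subgroup $A$ of index $5$. If $O_5(\cF_B)=1$, then $k(B)\le|D|/\sqrt3$.
\end{prop}
\begin{proof}
Put $\cF=\cF_B$ and $Z=Z(D)$. The group $D$ is non-abelian.

Suppose that $|D:Z|=25$. Every essential subgroup $Q$ is abelian of index $5$. By \cite[Lemma 1.10]{COS}, $Q=Z_Q\times U_Q$, where $O^{5'}(\Aut_\cF(Q))\cong SL_2(5)$ is trivial on $Z_Q$ and natural on $U_Q$, and $Z=Z_Q\times D'$. The diagonal tori of these groups $SL_2(5)$ extend to $D$. They generate a $5'$-group of automorphisms of $Z$ which is trivial on $Z/D'$, hence cyclic. So $Z_Q$ does not depend on $Q$. It is therefore normal in $\cF$, and $D\cong5^{1+2}_+$. By \cite{RV}, $\cF$ is the fusion system of $L_3(5)$, $L_3(5).2$ or $Th$. The groups contributing to \eqref{local} are then $GL_2(5)$ or $5'$-groups, so the sum is largest when the classes $\alpha_Q$ are trivial. It is then $29$, $25$ or $27$ respectively.

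Now let $|D:Z|\ge125$, so that $A$ is unique. By \cite[Lemmas 2.2 and 2.3]{COS}, there are at most five classes of essential subgroups $Q\ne A$. Each has the form $Z\langle x\rangle$ or $Z_2(D)\langle x\rangle$ with $x\notin A$, and $J:=O^{5'}(\Out_\cF(Q))\cong SL_2(5)$. In the first case $Q=Z_Q\times U_Q$ as above, with $|Z:Z_Q|=5$. In the second case $J$ is trivial on $Z_Q:=Z=Z(Q)$ and natural on $Q/Z$.

Only the pairs $(Q,x)$ with $x\in Z_Q$ contribute to \eqref{local}, since for other $x$ the centraliser has a non-trivial normal $5$-subgroup. The group $J$ has a unique projective simple module. So $Q$ contributes at most $k(Z_QK)$, where $K=\Out_\cF(Q)/J$. The kernel of $K$ on $Z_Q$ has order at most $4$ in the first case and is trivial in the second. By Theorem \ref{kGV} the contribution is at most $|Z|$.

No proper subgroup of such a $Q$ is centric. Indeed, either $Q$ is abelian, or its maximal subgroups containing $Z$ are conjugate to $Z_2(D)<A$. By Alperin's fusion theorem and Lemma \ref{normaliser}, all remaining pairs together contribute at most the number of characters in the block of $N_G(A,B_A)$. By \cite{KP}, this block is Morita equivalent to a twisted group algebra of an extension of $A$ by $W=\Aut_\cF(A)$. So that number is at most $k(AW)$. Since $|W|_5=5$, Lemma \ref{solv}, or Corollary \ref{linear} applied to $A/\Phi(A)$, gives $k(AW)\le\frac83|A|$. Thus
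\[k(B)\le\tfrac8{15}|D|+5|Z|\le\tfrac{43}{75}|D|<|D|/\sqrt3.\qedhere\]
\end{proof}

\section{The blocks of quasi-simple groups}\label{qs}

\begin{thm}\label{component}
Let $L$ be quasi-simple with centre of order prime to $5$. Let $b$ be a block of $L$ with defect group $D\ne1$ and $O_5(\cF_b)=1$. If $L\unlhd X$ has index prime to $5$ and $B$ is a block of $X$ covering $b$, then $k(B)\le|D|/\sqrt3$.
\end{thm}

\noindent
The proof occupies this section. We may assume that $b$ is $X$-stable. By Lemma \ref{transfer} and Proposition \ref{indexp}, we may also assume that $D$ has no abelian subgroup of index at most $5$. Put $S=L/Z(L)$.

Let $\mathsf P(x)=\prod_{i\ge1}(1-x^i)^{-1}$ and $\mathsf F(x)=\mathsf P(x)^5\prod_{i\ge1}\mathsf P(x^{5^i})^4$. Let $k_{a,w}$ be the coefficient of $x^w$ in $\mathsf F(x)^{5^{a-1}}$. Since $\log\mathsf F$ has non-negative coefficients, $k_{a,w}\le5^{(a-1)w}k_{1,w}$. The values of $k_{1,w}$ for $1\le w\le8$ are
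\[5,\ 20,\ 65,\ 190,\ 510,\ 1285,\ 3070,\ 7025,\]
and $k_{1,w}\le2^w\mathsf F(1/2)<570\cdot2^w$ in general. Hence
\begin{equation}\label{counts}
k_{a,w}\le5^{aw}\ \text{ for all }w,\qquad k_{a,w}\le5^{aw}/6\ \text{ for }w\ge5.
\end{equation}

As $X/X[b]$ is a section of $\Out(S)$, we have $k(B)\le o(S)k(b)\le o(S)k(S)$. If $S$ is sporadic, this is at most $216<5^4/\sqrt3$. If $S$ is of Lie type in characteristic $5$, we use \eqref{defchar}. If $S$ is alternating, then $b$ has weight $w\ge5$ and $|D|\ge5^{w+1}$. Each partition or bar partition labels at most two characters of $b$, so $k(B)\le4k_{1,w}$ and \eqref{counts} applies.

The Suzuki and Ree groups, the groups of types $G_2$, ${}^3D_4$ and $F_4$, and the groups with exceptional multiplier have abelian Sylow $5$-subgroups in characteristic different from $5$. So from now on $L=\bG^F/Z_0$, where $\bG$ is simple and simply connected of classical type or of type $E_n$, defined over $\FF_q$ with $5\nmid q$, and $Z_0$ is central. As in \cite{Ho,Ma}, we pass to isolated blocks by means of the following results.

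\begin{thm}\label{jordan}
Let $\bG$ be connected reductive over $\FF_q$ with $5\nmid q$. Let $s\in\bG^{*F}$ be a semisimple $5'$-element with connected centraliser, and let $c$ be a block in $\mathcal E_5(\bG^F,s)$.
\begin{enumerate}[label=(\alph*)]
\item \textup{(\cite{BDR})} Let $\bM$ be an $F$-stable Levi subgroup whose dual contains $C_{\bG^*}(s)$. Then $\pm R_\bM^\bG$ maps the characters of a block of $\bM^F$ bijectively onto those of $c$, preserving central characters. The two blocks have a common defect group and the same fusion system.
\item \textup{(\cite[Theorem 1.4]{En13})} Let $\bG$ have only classical factors, none of type ${}^3D_4$, and let $\bH$ be dual to $C_{\bG^*}(s)$. Then some unipotent block of $\bH^F$ has the same number of characters as $c$, and an isomorphic defect group and fusion system.
\end{enumerate}
\end{thm}

\heading{The exceptional groups}
\noindent
The Sylow $5$-subgroups have an abelian subgroup of index at most $5$, unless $L=E_8(q)$ with $q\equiv\pm1\pmod5$. They also have one in every proper Levi subgroup of $E_8(q)$. So $b$ is isolated by Theorem \ref{jordan}(a). By \cite{En00}, \cite[Theorem 1.2]{KM13} and the supplement in \cite{KM23}, $D$ is an extension of an abelian group by a Sylow $5$-subgroup of the relative Weyl group of $b$. Only for the principal block is the order of that group divisible by $25$.

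So let $b$ be the principal block, and let $5^a$ be the $5$-part of $q^2-1$. Then $|D|=5^{8a+2}$. Let $W=W(E_8)$, with exponents $m_i$. The number of classes of $5$-elements in the dual group is
\[\frac1{|W|}\sum_{w\in W}|\bT_w^F|_5\le25\prod_{i=1}^8\frac{5^a+m_i}{1+m_i}<25\cdot15\cdot5^{8(a-1)},\]
by the Shephard--Todd formula. Each Lusztig series has at most $166$ characters. We apply Lemma \ref{gamma} to the toral subgroup of $D$, where $|W:W'|=2$ and $|\Gamma|\le2$. This gives $k(B)/|D|<4\cdot166\cdot15/5^8<1/\sqrt3$.

\heading{The classical groups}
\noindent
We first arrange for centralisers to be connected. Let $\bT$ be a maximally split torus and put $\tilde\bG=(\bG\times\bT)/Z(\bG)_{5'}$. Then $\tilde\bG^F=\tilde G\times\bT_5^F$, where $\Delta=\tilde G/\bG^F$ is an abelian $5'$-group. Semisimple $5'$-elements of $\tilde\bG^*$ have connected centralisers. The action of $X$ on $L$ extends to $\tilde L=\tilde G/Z_0$. So we can form
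\[\tilde X=(\tilde L\rtimes X)/\{(l,l^{-1})\mid l\in L\},\]
which acts on $\tilde X/X=\Delta$ by affine maps.

We now use the duality for crossed products by abelian groups. Let $Z$ be the group of $|\Delta|$-th roots of unity, and let $Y$ be the group of functions $z\lambda$ on $\Delta$ with $z\in Z$ and $\lambda\in\Irr(\Delta)$. Evaluation at $1$ is a character of $Y$ whose stabiliser in $\tilde X$ is $X$. By the Fong--Reynolds theorem, $B$ is Morita equivalent to a block of $Y\rtimes\tilde X$. This group contains $Z\times\tilde L$ as a normal subgroup of index prime to $5$. Therefore the bound of Lemma \ref{gamma} holds for $k(B)$, with $c$ a block of $\tilde L$ covering $b$. By Lemma \ref{transfer}, $O_5(\cF_c)=1$.

Let the block of $\tilde\bG^F$ dominating $c$ lie in $\mathcal E_5(\tilde\bG^F,s)$. Choose $\bM$ minimal in Theorem \ref{jordan}(a), so that $s$ is isolated in $\bM^*$. Then $c$ has the same number of characters and the same fusion system as a block of $\bM^F/Z(\tilde\bG)^F_5$. In particular, $Z(\bM)_5^F=Z(\tilde\bG)_5^F$.

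\emph{Case 1: $|Z([\bM,\bM]^F)|$ is prime to $5$.} Let $\bH$ be as in Theorem \ref{jordan}(b) for $\bM$. Its simple factors are those of $\bM$ of type $A$, together with factors whose centres are $2$-groups. So $Z(\bM)_5^F$ and $Z(\bH)^F_5$ are direct factors of $\bM^F$ and $\bH^F$, of the same order. It follows that $\cF_c\cong\cF_{c_1}\times\dots\times\cF_{c_t}$ and $k(c)=\prod_jk(c_j)$. Here the $c_j$ are unipotent blocks of positive defect of simply connected classical groups with centre of order prime to $5$, and $O_5(\cF_{c_j})=1$.

By \cite{CE} and \cite{Ma}, a defect group $D_j$ of $c_j$ is an extension of an abelian group $A_j$ by a Sylow $5$-subgroup of $W_j=\Aut_{\cF_{c_j}}(A_j)$. Moreover, one of the following holds, for some $a\ge1$ and $d\in\{2,4\}$.
\[
\begin{array}{|c|c|c|c|c|}\hline
W_j&A_j&k(c_j)\le&|W_j:W_j'|&|N_{GL(\Omega_1(A_j))}(W_j):W_j|\\ \hline
G(d,1,w)&(C_{5^a})^w&k_{a,w}&2d&4/d\\
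G(d,2,w)&(C_{5^a})^w&2k_{a,w}&d&8/d\\
\fS_w,\ 5\nmid w&(C_{5^a})^{w-1}&5^{-a}k_{a,w}&2&4\\ \hline
\end{array}
\]
We have $w\ge5$ because $D_j$ is non-abelian. So $k(c_j)\le|A_j|/3\le|D_j|/15$ by \eqref{counts}. No element of $D$ outside $A=\prod A_j$ acts quadratically on $A$. Hence $A$ is the largest abelian normal subgroup of $D$. The $\Omega_1(A_j)$ are pairwise non-isomorphic irreducible modules for $W=\prod W_j$, so the group $\Gamma$ of Lemma \ref{gamma} permutes them, say as $\Pi\le\fS_t$. The last two columns have product $8$. By \eqref{perm},
\[k(B)\le(8/15)^t\,k(\Pi)\,|D|\le0.57\,|D|<|D|/\sqrt3 .\]

\emph{Case 2: $5$ divides $|Z([\bM,\bM]^F)|$.} A central element of order $5$ in a factor of $[\bM,\bM]^F$ is central in $\bG$. So $\bG$ is of type $A$, and $[\bM,\bM]^F$ is a single factor $SL_w^\epsilon(q')$ with $5\mid w$ and $5^a:=(q'-\epsilon)_5>1$. The element $s$ is central in $\bM^*$. Hence $c$ has the same number of characters and the same fusion system as the principal block of a group $H\le PGL^\epsilon_w(q')$ containing $PSL_w^\epsilon(q')$ with $5$-power index. By our assumption on $D$, we have $w\ge10$.

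The principal block of $GL_w^\epsilon(q')$ has $k_{a,w}$ characters. The $5^a$ linear characters of $5$-power order act on them, and $k_{a,w/5}$ of them have a non-trivial stabiliser. By Clifford theory, the principal block of $SL^\epsilon_w(q')$ has at most $5^{-a}(k_{a,w}+5^{2a}k_{a,w/5})$ characters. Since $|PSL^\epsilon_w(q')|_5\ge5^{a(w-1)+1}$, Lemma \ref{basic}(b) and \eqref{counts} give
\[k(c)\le\tfrac15\big(\tfrac16+5^{-6}\big)|D|<|D|/15.\]
Let $A$ be the toral subgroup of $D$. Then $W=\fS_w$, and $A$ is indecomposable with only one non-trivial composition factor in $A/5A$. So $\Gamma$ consists of scalars and has order at most $4$. Lemma \ref{gamma} gives $k(B)\le\frac8{15}|D|$. This completes the proof of Theorem \ref{component}. \qed

\section{Proofs of the main statements}

\begin{proof}[Proof of Theorem \ref{A}]
Put $Q=O_5(G)$. The group $H=G/Q$ is faithful on $V=Q/\Phi(Q)$, and $k(G)\le|\Phi(Q)|\,k(VH)$ by Lemma \ref{basic}(b). If $5$ divides $|H|$, then $k(G)\le\frac35|G|_5$ by Lemma \ref{solv} and Corollary \ref{linear}. Otherwise $G=QH$, and $k(G)\le|Q|$ by Theorem \ref{kGV}.

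It remains to treat $G=QH$ with $Q$ non-abelian. After passing to a quotient, $Z=Q'$ is a minimal normal subgroup of $G$. Let $1\ne\lambda\in\Irr(Z)$, and let $R$ be the radical of the form $\lambda([x,y])$ on $Q$. The characters of $Q$ over $\lambda$ correspond to the extensions of $\lambda$ to $R$, and $H_\lambda$ fixes one of these. So at most $k((R/Z)H_\lambda)\le|R:Z|\,k(C)$ characters of $G$ lie over $\lambda$, where $C=C_{H_\lambda}(R/Z)$. The group $C$ acts faithfully on the symplectic space $Q/R\ne1$ and contains no scalar of order $4$. Hence $2k(C)\le k(C\FF_5^\times)\le|Q:R|$ by Theorem \ref{kGV}. Summing over $\lambda$, we get
\[k(G)\le|Q:Z|\Big(1+\frac{|Z|-1}2\Big)\le\tfrac35|Q|.\qedhere\]
\end{proof}

The following lemma allows us to remove one component at a time.

\begin{lem}\label{peel}
Let $L\unlhd M$ and $b$ be as in Theorem \ref{component}, with $b$ faithful and $M$-stable. Suppose that $M/LC$ is a $5'$-group, where $C=C_M(L)$, and let $B$ cover $b$. Then there is a group $C^*$ containing $C$ with index prime to $5$, which normalises every normal subgroup of $M$ inside $C$. Moreover, there is a block $B^*$ of $C^*$ covering a block of $C$ covered by $B$, such that $k(B)\le k(B^*)|D|/\sqrt3$.
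\end{lem}
\begin{proof}
Let $U$ be the group of units of $\kk Lb$ which act on it like some element of $M[b]$. Then $U/\kk^\times L$ is a central extension of a finite $5'$-group by the $5$-group $1+J(Z(\kk Lb))$. So it has a unique complement. Inside the preimage of this complement, choose a finite $M$-stable group $L^+\ge L$ inducing the same automorphisms as $U$. Then $L^+/L$ is a $5'$-group, and $u\mapsto u\otimes uL$ gives
\[\kk L^+b\cong\kk Lb\otimes\kk[L^+/L].\]
Let $b^+$ be the block belonging to the trivial character of $L^+/L$. Put
\[M^*=(L^+\rtimes M)/\{(l,l^{-1})\mid l\in L\},\qquad C^*=C_{M^*}(L^+).\]
Then $\kk M^*b^+\cong\kk Mb$ and $M^*[b^+]=L^+C^*$. View $B$ as a block of $M^*$, and let $B^*$ be a block of $C^*$ covered by it. Since $L^+$ centralises $C$, the group $C^*$ has the stated properties.

Let $\theta\in\Irr(B^*)$. By Clifford theory, the characters of $M^*$ over $\theta$ and $b^+$ correspond to characters of a central extension $X$ of $M^*_\theta/C^*$ containing $L^+$. These lie over $b^+$ and over one character of the central kernel. As $L$ covers a Sylow $5$-subgroup of the quotient, we may take this kernel to be a $5'$-group. Since $X[b^+]$ is the product of $L^+$ with the kernel, the characters in question form one block. By Theorem \ref{component} there are at most $|D|/\sqrt3$ of them. Every character of $B$ lies over some such $\theta$.
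\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $(G,B)$ be a counterexample for which first $|D|$ and then $|G:O_{5'}(Z(G))|$ is minimal. By the Fong--Reynolds theorem, every block of a normal subgroup covered by $B$ is $G$-stable. By \cite{KP}, a normal subgroup whose covered block is nilpotent lies in $Z(G)O_5(G)$. By Lemma \ref{normaliser}, $O_5(\cF_B)=O_5(G)$.

Suppose that $G$ has no components. Then $F^*(G)=O_5(G)\times Z$ with $Z=O_{5'}(Z(G))$. So $D$ is a Sylow subgroup, $k(B)\le k(G/Z)$, and Theorem \ref{A} gives a contradiction.

Let $E=L_1\cdots L_n$ be the product of a conjugacy class of components, and put $Y=O_5(E)$. If $(D\cap E)/Y$ were abelian, then $D\cap E$ would have a central series of strongly closed subgroups. It would be normal in $\cF_B$ \cite[\S I.4]{AKO}, hence central in $E$, and the covered block of $E$ would be nilpotent. So $(D\cap E)/Y$ is non-abelian.

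We claim that we may assume $Y=1$. The block $B$ is the only one covering a block $c$ of $C_G(Y)$. Let $\bar c$ be the dominated block of $C_G(Y)/Y$, and let $B'$ be the unique block of $Y\rtimes G/Y$ covering $\bar c$. Its defect group $Y\rtimes D/Y$ is non-abelian of order $|D|$. For $\lambda\in\Irr(Y)$, the characters of $B'$ over $\lambda$ correspond to those of $G_\lambda/Y$ over $\bar c$. Lemma \ref{central}, applied to $G_\lambda/\ker\lambda$, shows that $B$ has at most as many. So $k(B)\le k(B')$, and $B'$ is again a minimal counterexample. This proves the claim. We may also assume that $B$ is faithful.

Let $b_i$ be the block of $L_i$ covered by $B$. It has positive defect. Since $O_5(\cF_B)\cap E=1$, Lemma \ref{transfer} gives $O_5(\cF_{b_i})=1$. Put $C=C_G(E)$, let $G_0$ be the intersection of the normalisers of the $L_i$, and define $M$ by $M/EC=O_{5'}(G_0/EC)$. Let $b_M$ be the block of $M$ covered by $B$. We apply Lemma \ref{peel} to $L_1,\dots,L_n$ in turn. The block we end with has defect groups of order $|D\cap C|<|D|$, so it satisfies the theorem. Hence
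\[k(b_M)\le3^{-n/2}\,|D\cap E|\,|D\cap C|=3^{-n/2}\,|D\cap M|.\]
The group $G_0/M$ is solvable with $O_{5'}(G_0/M)=1$. So $k(G_0/M)\le|G_0:M|_5$ by Theorem \ref{A}. As all covered blocks are stable, we also have $|D\cap G_0|=|D\cap M|\,|G_0:M|_5$. Finally, $G/G_0\le\fS_n$. Lemma \ref{basic}(b) and \eqref{perm} now give
\[k(B)\le k(b_M)\,k(G_0/M)\,k(G/G_0)\le\tfrac23|D|,\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Apply Lemma \ref{central} and then Theorem \ref{B} to the dominated block of $G/Z$, whose defect group is $D/Z$.
\end{proof}

\end{document}
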